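\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\nb}{\nabla}
\newcommand{\dd}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\cj}{\overline}
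\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Almost sure global well-posedness of the quintic NLS on $\T^3$]
{On the almost sure global well-posedness of the periodic three-dimensional quintic Schr\"odinger equation below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing energy-critical quintic nonlinear Schr\"odinger equation (NLS) on $\T^3$ with the Gaussian initial data of infinite energy for which Nahmod and Staffilani constructed local-in-time solutions. We prove that, when the regularity is slightly below $H^1(\T^3)$, the equation is almost surely globally well-posed, with no restriction on the size of the data. The main step is an a priori bound on a modified energy of the nonlinear part of the solution. We obtain it by combining (i) a Morawetz-type estimate, (ii) a metric entropy bound for the potential generated by the solution, and (iii) Gaussian concentration of measure.
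\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SEC:1}

\subsection{The energy-critical NLS on the three-dimensional torus}
We study the defocusing quintic nonlinear Schr\"odinger equation (NLS) on $\T^3=(\R/2\pi\Z)^3$:
\begin{equation}\label{NLS}
\begin{cases}
i\dt u+\Delta u=F(u):=|u|^4u\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in\R\times\T^3.
\end{equation}
We normalize the measure on $\T^3$ to have total mass one. Smooth solutions conserve the mass $\int|u|^2dx$ and the energy
\[
E(u)=\frac12\int|\nb u|^2dx+\frac16\int|u|^6dx,
\]
and the scaling critical space is the energy space $H^1(\T^3)$. Herr-Tataru-Tzvetkov \cite{HTT} developed the local and small data theory in this space, and Ionescu-Pausader \cite{IP} proved global well-posedness for all $u_0\in H^1(\T^3)$. Below $H^1$ the problem is supercritical, and norm inflation rules out a deterministic theory; see \cite{CCT}.

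Since the work of Bourgain \cite{BO96}, it is known that random data may nevertheless produce good solutions. We consider
\begin{equation}\label{rand}
\phi^\omega=\sum_{n\in\Z^3}g_n(\omega)\,a_n\,e^{in\cdot x},
\qquad\text{where}\quad
\sup_{n}\ \jb{n}^{\frac52-\al}|a_n|<\infty
\end{equation}
and $\{g_n\}$ are independent standard complex Gaussian random variables. Almost surely, $\phi^\omega\in H^s(\T^3)$ for all $s<1-\al$. The model case is $a_n=\jb{n}^{-\frac52+\al}$ with $\al\ge0$. Then $\phi^\omega\notin H^{1-\al}(\T^3)$ almost surely, and in particular the energy is infinite.

For these data with small $\al>0$, Nahmod-Staffilani \cite{NS} proved almost sure local well-posedness of \eqref{NLS}. They also showed that, for each fixed $T$, the solution exists up to time $T$ with positive probability. The local theory has since been extended to much rougher data by Deng-Nahmod-Yue \cite{DNY} and to non-algebraic nonlinearities by Luo \cite{Luo}. To our knowledge, it has remained open whether the solutions of \cite{NS} are almost surely global, for any $\al\ge0$. Our result gives a positive answer for small $\al$. We write $S(t)=e^{it\Delta}$.

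\begin{theorem}\label{THM:1}
There exists an absolute constant $\al_0>0$ with the following property. Let $0\le\al\le\al_0$ and let $\phi^\omega$ be as in \eqref{rand}. Then, for almost every $\omega$ and for every $v_0\in H^1(\T^3)$, the equation \eqref{NLS} with $u_0=v_0+\phi^\omega$ has a global solution $u$, which belongs to $C(\R;H^s(\T^3))$ for all $s<1-\al$. Moreover, the following statements hold.

\smallskip\noindent
\textup{(i)} With $\theta(t)=3\int_0^t\int|u|^4dxdt'$, we have
\[
u(t)=e^{-i\theta(t)}\big(S(t)\phi^\omega+v(t)\big),\qquad v\in C(\R;H^1(\T^3)),\qquad
\|v(t)\|_{H^1}\le C(\omega,v_0)\jb{t}^{\frac1{50}}.
\]
\textup{(ii)} On each compact interval $I\ni0$, $u$ is the unique solution in the class $C(I;L^2)\cap Y^0(I)\cap Z(I)$ defined in Section \ref{SEC:space}.

\smallskip\noindent
\textup{(iii)} Let $u^L$ be the smooth solution whose initial condition is the Fourier truncation of $u_0$ to $\{|n|\le L\}$. As $L\to\infty$ through dyadic values, $u^L\to u$ in $C([-T,T];H^s(\T^3))$ for all $T>0$ and $s<1-\al$.
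\end{theorem}

When no invariant measure is available, the usual way to globalize is to bound the energy of the nonlinear part $v$. This was done for wave equations in \cite{BT,OP}; see also the high-low argument in \cite{CO}. For the energy-critical NLS, B\'enyi-Oh-Pocovnicu \cite{BOP} showed on $\R^4$ that such a bound implies global existence; see \cite{Bre} for a conditional result on $\R^3$. Oh-Okamoto-Pocovnicu \cite{OOP} proved the bound on $\R^5$ and $\R^6$. Other results on $\R^d$ use radial symmetry \cite{KMV,DLM} or a randomization on shrinking frequency cubes \cite{SSW}. In both cases the random linear solution gains derivatives in space-time norms, which does not happen on the torus. On $\T^3$, the perturbative scheme of \cite{BOP} was used in \cite{LOT} for a stochastic version of \eqref{NLS} whose solutions have finite energy.

\begin{remark}
The constant $\al_0$ produced by the proof is very small, and we do not cover the full range of the local theory in \cite{NS,DNY}. The pointwise bound on $a_n$ in \eqref{rand} is used in an essential way: it says that no small group of Fourier modes carries a large part of the energy allowed in a dyadic shell. We do not treat the randomization of an arbitrary function in $H^s(\T^3)$.
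\end{remark}

\subsection{The energy bound}
As in \cite{NS}, we replace $u$ by $e^{i\theta}u$. This leads to the gauged equation
\begin{equation}\label{GNLS}
i\dt u+\Delta u=\NN(u):=F(u)-m(u)u,\qquad m(u):=3\int|u|^4dx.
\end{equation}
Write $u=z+v$, where $z=S(t)\phi^\omega=\sum_Nz_N$ is decomposed into dyadic shells. Our starting point is the modified energy
\begin{equation}\label{ME}
\E(v)=\frac12\int|\nb v|^2dx+\frac16\int|v+z|^6dx,
\end{equation}
whose analogue on $\R^5$ was used in \cite{OOP} (see also \cite{LM}). Formally, conservation of $E(u)$ gives
\begin{equation}\label{ME2}
\Big[\E(v)\Big]_0^t=-\sum_N\Big[\Re\jb{\nb v,\nb z_N}\Big]_0^t,
\qquad \jb{f,h}:=\int f\,\cj h\,dx.
\end{equation}
The $N$th term is at most $N^{2\al}\|v\|_{L^\infty_tH^1_x}$. If $\al$ is small, we may therefore discard all frequencies up to a large power of $\|v\|_{L^\infty_tH^1_x}$. For the other frequencies we must gain a negative power of $N$, at a cost which is \emph{polynomial} in $\|v\|_{L^\infty_tH^1_x}$. Critical space-time norms of $v$ cannot be used here, since no polynomial bound on them is known.

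A direct estimate of the time derivative would require $\|\PP_NF(u)\|_{L^1_{t,x}}\ll N^{-1}$, whereas the energy only gives $N^{-1/2}$. We proceed in three steps.

\smallskip\noindent
(a) We prove a Morawetz-type estimate in $L^{8/3}_tL^8_x$, with a weight solving a Monge-Amp\`ere equation. This is an adaptation of Serre's compensated integrability \cite{Serre} for gas dynamics. It improves $N^{-1/2}$ to $N^{-5/6}$, which is still not sufficient.

\smallskip\noindent
(b) We show that the effect of $u$ on waves of frequency $N$ is described, up to small errors, by $N^{3-c}$ parameters. They specify a potential $W$, coming from the region where $u$ is of moderate size, and a small space-time set $\Xi$, where $u$ is large.

\smallskip\noindent
(c) For a \emph{fixed} pair $(W,\Xi)$, a small change of $\nb z_N$ typically produces a linear solution which is bounded, negligible on $\Xi$, and hardly scattered by $W$. The actual pair depends on $z_N$ in an unknown way. However, $z_N$ has about $N^3$ degrees of freedom, and Gaussian concentration allows us to treat all pairs at once. Testing the equation against the modified solution then bounds the $N$th term in \eqref{ME2}.

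\smallskip
Playing concentration of measure against a union bound is a classical device in high-dimensional geometry; see \cite{Ledoux}. The correction of a random wave by a rough potential in (c) is related to the adapted linear evolutions of \cite{Bri,DNY}. In those works the potential is independent of the wave, and here step (b) replaces this independence.

\smallskip
The paper is organized as follows. Sections \ref{SEC:prob} and \ref{SEC:space} collect standard probabilistic and deterministic facts, and Section \ref{SEC:nonlin} contains the nonlinear estimates for the local theory. Step (a) is carried out in Section \ref{SEC:Mor}, and steps (b) and (c) in Section \ref{SEC:energy}. We prove Theorem \ref{THM:1} in Section \ref{SEC:proof}.

\smallskip\noindent
\textbf{Conventions.} The symmetry $u(t)\mapsto\cj{u(-t)}$ preserves the class \eqref{rand}, so we only treat $t\ge0$. We set
\[
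\eta=\tfrac1{200},\qquad \al_0=\tfrac{\eps}{100},
\]
where $0<\eps\ll\eta$ is an absolute constant fixed in Section \ref{SEC:energy}. Since \eqref{rand} is an upper bound, we take $\al=\al_0$ in all the estimates. The letters $L,M,N,R$ denote dyadic integers. Fix a smooth function $\gamma:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\PP_{\le N}$ have symbol $\gamma(|n|/N)$, and set $\PP_{>N}=\Id-\PP_{\le N}$, $\PP_1=\PP_{\le1}$, and $\PP_N=\PP_{\le N}-\PP_{\le N/2}$ for $N\geq2$. Constants may depend on $\eps$ and $\{a_n\}$.

\section{Probabilistic lemmas}\label{SEC:prob}

We need three facts about Gaussian vectors. The first two are elementary. The third is the concentration inequality of Borell and Sudakov-Tsirelson; see \cite{Ledoux}.

\begin{lemma}\label{LEM:G}
Let $g$ be a standard Gaussian vector in $\C^d$. The following hold with constants independent of $d$.
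\begin{itemize}
\item[(i)] If $\ell:\C^d\to\C$ is real-linear, then $P(|\ell(g)|>r\|\ell\|)\le Ce^{-cr^2}$.
\item[(ii)] If $B$ is a linear or antilinear map into a Hilbert space, then $\mathbb E\|Bg\|^2=\|B\|_{\textup{HS}}^2$.
\item[(iii)] If $\Phi:\C^d\to\R$ is $b$-Lipschitz and $P(\Phi(g)\le\mu)\ge\frac12$, then $P(\Phi(g)>\mu+br)\le e^{-cr^2}$.
\end{itemize}
\end{lemma}

Let $\mathcal H_N\subset L^2(\T^3)$ be the span of the modes $e^{in\cdot x}$ with $N/2<|n|\le N$ (with $|n|\le1$ if $N=1$). Let $\phi_N^\omega$ be the orthogonal projection of $\phi^\omega$ onto $\mathcal H_N$, and set
\[
z_N=S(t)\phi^\omega_N,\qquad z^L=\sum_{N\le L}z_N .
\]

\begin{lemma}\label{LEM:z}
Almost surely, there exists $C_\omega<\infty$ such that, for all $n$ and $N$,
\begin{equation}\label{z}
|g_na_n|\le C_\omega\jb{n}^{-\frac52+2\al},\qquad
N\|z_N\|_{L^\infty(\R\times\T^3)}+\|\nb z_N\|_{L^\infty(\R\times\T^3)}\le C_\omega N^{2\al}.
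\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{LEM:G}\,(i) and the Borel-Cantelli lemma. It shows that $z_N$, which is $2\pi$-periodic in $t$, has Lipschitz constant $O_\omega(N^3)$. Hence it suffices to bound $z_N$ on a grid of $N^{O(1)}$ points. At each point, $z_N$ is Gaussian with variance $O(N^{-2+2\al})$, and we conclude in the same way. The bound on $\nb z_N$ follows from Bernstein's inequality.
\end{proof}

Except in Subsection \ref{SUB:test}, we work with a fixed $\omega$ for which \eqref{z} holds.

\section{Function spaces and the deterministic theory}\label{SEC:space}

In this section, we recall the spaces of \cite{HTT}. For a compact interval $I$ and $b:I\to\C$, let
\[
\|b\|_{V^2(I)}^2=\sup_I|b|^2+\sup_{t_0<\dots<t_K}\sum_k|b(t_k)-b(t_{k-1})|^2 ,
\]
where the points $t_k$ lie in $I$.

\begin{definition}
We set
\[
\|u\|_{Y^s(I)}^2=\sum_{n\in\Z^3}\jb{n}^{2s}\big\|e^{it|n|^2}\widehat u(t,n)\big\|_{V^2(I)}^2,
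\qquad
\|f\|_{Y^*(I)}=\sup_{\|h\|_{Y^0(I)}\le1}\bigg|\int_I\jb{f,h}\,dt\bigg|,
\]
where $h$ ranges over functions with finitely many spatial frequencies. We also set
\[
\|u\|_{Z(I)}^2=\sum_Mc_M(u)^2,\qquad
c_M(u)=\sum_{r\in\{\frac{21}5,\frac{21}2\}}M^{\frac5r-\frac12}\|\PP_Mu\|_{L^r(I\times\T^3)}.
\]
\end{definition}

Clearly $\|u\|_{L^\infty_tH^s_x}\le\|u\|_{Y^s}$ and $\|f\|_{Y^*}\le\|f\|_{L^1_tL^2_x}$. A function in $Y^s(I)$ with continuous Fourier coefficients lies in $C(I;H^s)$. The next lemma is contained in \cite[Proposition 2.11 and Corollary 3.2]{HTT}; its second part rests on Bourgain's Strichartz estimate \cite{BO93}.

\begin{lemma}\label{LEM:lin}
Let $|I|\le1$ and $t_0\in I$.
\begin{itemize}
\item[(i)] If $i\dt u+\Delta u=f\in L^1(I\times\T^3)$, then $\|u\|_{Y^0(I)}\les\|u(t_0)\|_{L^2}+\|f\|_{Y^*(I)}$.
\item[(ii)] If the spatial frequencies of $u$ lie in a cube of side $M$ with arbitrary center, then $\|u\|_{L^r(I\times\T^3)}\les M^{\frac32-\frac5r}\|u\|_{Y^0(I)}$ for $r>4$.
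\end{itemize}
\end{lemma}

By Lemma \ref{LEM:lin}\,(ii), interpolation, the Littlewood-Paley inequality, and \eqref{z}, we have
\begin{equation}\label{Z}
\|u\|_{L^{10}_{t,x}}\les\|u\|_{Z}\les\|u\|_{Y^1},\qquad
\|\PP_{>M}u\|_{L^8_{t,x}}\les M^{-\frac18}\|u\|_Z,\qquad
\|z^L\|_{Z(I)}\les_\omega|I|^{\frac1{11}}
\end{equation}
on intervals of length at most $1$. If $u\in Z(I)$, then $\|u\|_{Z(J)}$ depends continuously on the endpoints of $J\subset I$. Moreover, Minkowski's inequality gives $\sum_j\|u\|_{Z(I_j)}^{21/2}\les\|u\|_{Z(I)}^{21/2}$ for any partition $\{I_j\}$ of $I$. Thus $I$ can be divided into subintervals on which $\|u\|_Z\le c$, whose number depends only on $c$ and $\|u\|_{Z(I)}$.

We use the theorem of Ionescu-Pausader in the uniform form in which it is proved in \cite[Theorem 1.1 and Section 6]{IP}. The $X^1$-norm used there controls the $Y^1$-norm.

\begin{lemma}\label{LEM:IP}
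For every $A>0$, there exists $K(A)<\infty$ such that the solution $w$ to \eqref{NLS} with $\|w(t_0)\|_{H^1}\le A$ is global and satisfies $\|w\|_{Y^1([t_0,t_0+1])}\le K(A)$.
\end{lemma}

By persistence of regularity \cite{HTT}, smooth data give global smooth solutions. By a \emph{truncated solution}, we mean the global smooth solution
\[
u=z^L+v
\]
to the gauged equation \eqref{GNLS} whose initial condition is the truncation of $v_0+\phi^\omega$ to $\{|n|\le L\}$. All the estimates below are uniform in $L$.

\section{Nonlinear estimates}\label{SEC:nonlin}

The first estimate is deterministic. It is a variant of those in \cite{HTT,KV}.

\begin{lemma}\label{LEM:pot}
Let $|I|\le1$ and $V=f_1f_2f_3f_4$. Then
\[
\|Vh\|_{Y^*(I)}+\|V\cj h\|_{Y^*(I)}\les\|h\|_{Y^0(I)}\prod_{i=1}^4\|f_i\|_{Z(I)}.
\]
\end{lemma}

\begin{proof}
Normalize $\|f_i\|_Z=1$. Set $c_M=\sum_ic_M(f_i)$ and $\tilde c_M=\sum_{M'\le M}(M'/M)^{1/42}c_{M'}$. Both sequences are bounded in $\ell^2$, and $\|\PP_{\le M}f_i\|_{L^{21/2}_{t,x}}\les M^{1/42}\tilde c_M$. Telescoping the products $\prod_i\PP_{\le M}f_i$, we write $V=\sum_MV_M$ in $L^2_{t,x}$. Here $V_M$ is a sum of products with one factor $\PP_Mf_i$ and three factors of the form $\PP_{\le M}f_j$ or $\PP_{\le M/2}f_j$. By H\"older's inequality,
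\[
\|V_M\|_{L^{21/11}_{t,x}}\les M^{\frac12-\frac{25}{21}+\frac3{42}}c_M\tilde c_M^{\,3}=M^{-\frac{13}{21}}c_M\tilde c_M^{\,3}.
\]
Decompose $h$ and a test function $h'$ into frequency cubes of side $M$. Since $V_M$ has frequencies $O(M)$, each cube for $h$ interacts with $O(1)$ cubes for $h'$, and conversely. Lemma \ref{LEM:lin}\,(ii) with $r=\frac{21}5$ and the Cauchy-Schwarz inequality give
\[
\bigg|\int_I\jb{V_Mh,h'}dt\bigg|+\bigg|\int_I\jb{V_M\cj h,h'}dt\bigg|\les M^{\frac{13}{21}}\|V_M\|_{L^{21/11}_{t,x}}\|h\|_{Y^0}\|h'\|_{Y^0}.
\]
Summing in $M$ completes the proof.
\end{proof}

Note that $\nb\NN(u)=\LL_u\nb u$, where
\[
\LL_uh:=F'(u)h-m(u)h,\qquad F'(u)h:=3|u|^4h+2|u|^2u^2\,\cj h.
\]
The second estimate treats the term in which the derivative falls on the random part.

\begin{lemma}\label{LEM:rnd}
Let $|I|\le1$ and let $u=z^L+v$ be a truncated solution with $\|v\|_{L^\infty(I;H^1)}\le A$. Then
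\[
\|\LL_u\nb z^L\|_{Y^*(I)}\le C(A,\omega)\,|I|^{\frac14}\big(1+\|u\|_{Z(I)}\big)^4.
\]
\end{lemma}

\begin{proof}
Implicit constants depend on $A$ and $\omega$. By \eqref{z} and \eqref{Z},
\[
\|\LL_u\nb z_N\|_{L^1_tL^2_x}\les|I|^{\frac12}N^{2\al}\|u\|_Z^4.
\]
By taking a geometric mean and summing in $N$, it suffices to prove
\begin{equation}\label{rnd1}
\|\LL_u\nb z_N\|_{Y^*}\les N^{-\frac1{200}}(1+\|u\|_Z)^4.
\end{equation}
Let $M\sim N^{1/12}$ and $u'=\PP_{\le M}u$. By \eqref{z} and \eqref{Z},
\[
\|(\LL_u-\LL_{u'})\nb z_N\|_{L^1_tL^2_x}\les M^{-\frac18}N^{2\al}\|u\|_Z^4,
\]
which is acceptable. Next, by the definition of $m$,
\[
\LL_{u'}h=\sum_{0<|k|\le8M}b_k(t)e^{ik\cdot x}h+\sum_{|k|\le8M}\tilde b_k(t)e^{ik\cdot x}\,\cj h .
\]
The equation gives $\|\dt u'\|_{L^2}\les M^2$. Since $\|u'\|_{L^6}\les1$, the coefficients $b_k,\tilde b_k$ are $O(M^2)$ in $C^1(I)$.

For $b\in V^2(I)$, extended by zero, we have $\|b(\cdot+\tau)-b\|_{L^2}\les|\tau|^{1/2}\|b\|_{V^2}$. Taking $\tau=\pi/\Omega$ when $|\Omega|\geq1$, we obtain $|\int_Ie^{it\Omega}b\,dt|\les\jb{\Omega}^{-1/2}\|b\|_{V^2}$. Hence, by the Cauchy-Schwarz inequality in $n$ and \eqref{z}, each term of $\LL_{u'}\nb z_N$ has $Y^*$-norm at most
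\[
CM^2\bigg(N^{-3+4\al}\sum_{\jb{n}\sim N}\jb{\Omega(n,k)}^{-1}\bigg)^{\frac12},
\]
where $\Omega=|n+k|^2-|n|^2$ in the first sum and $\Omega=|k-n|^2+|n|^2$ in the second. In the first case some $k_i$ is nonzero, and $\Omega$ is an injective integer-valued function of $n_i$. In the second case $\jb{\Omega}\gtrsim N^2$. Thus the sum over $n$ is $O(N^2\log 2N)$, and
\[
\|\LL_{u'}\nb z_N\|_{Y^*}\les M^5N^{-\frac12+3\al}\les N^{-\frac1{12}+3\al}.
\]
This proves \eqref{rnd1}.
\end{proof}

\section{A Morawetz-type estimate}\label{SEC:Mor}

We rely on the solvability of the periodic Monge-Amp\`ere equation, a special case of Yau's theorem \cite{Yau}; see also \cite{Li}. \emph{For each smooth $D>0$ on $\T^3$ with $\int D=1$, there is a unique smooth $\psi$ with $\int\psi=0$ such that}
\begin{equation}\label{MA}
H:=\Id+\nb^2\psi>0,\qquad \det H=D.
\end{equation}
Since $\dd_j^2\psi\ge-1$ and $\psi$ is periodic, we have
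\begin{equation}\label{MA2}
\|\nb\psi\|_{L^\infty}\les1,\qquad\int\tr H=3.
\end{equation}
The cofactor matrix $DH^{-1}$ is divergence-free. Hence the linearization of \eqref{MA} is $\dv(DH^{-1}\nb\,\cdot\,)$, which is invertible on functions of mean zero. By the implicit function theorem, $\psi$ depends smoothly on a parameter whenever $D$ does.

The following inequality and its proof are due to Serre \cite{Serre}.

\begin{lemma}\label{LEM:Serre}
Let $B$ be a smooth field of positive definite symmetric $3\times3$ matrices on $\T^3$. Then
\[
\bigg(\int(\det B)^{\frac12}\bigg)^{\frac23}\les\int\big(\tr B+|\dv B|\big).
\]
\end{lemma}

\begin{proof}
Let $J=\int(\det B)^{1/2}$ and solve \eqref{MA} with $D=J^{-1}(\det B)^{1/2}$. By the arithmetic-geometric mean inequality,
\[
J^{\frac23}=\int(\det B\det H)^{\frac13}\le\frac13\int\tr(BH)=\frac13\int\big(\tr B-\dv B\cdot\nb\psi\big).
\]
Now use \eqref{MA2}.
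\end{proof}

We state the main estimate for an approximate system of conservation laws. In contrast with gas dynamics, the stress tensor contains the term $-\nb^2\s$, which has no sign. We handle it by a computation with third derivatives in the spirit of Calabi \cite{Cal}.

\begin{proposition}\label{PROP:Mor}
Let $\s\ge1$ be a function, $q,q',f$ vector fields, and $\Theta$ a symmetric matrix field, all real and smooth on $[0,T]\times\T^3$. Suppose that
\begin{equation}\label{cons}
\dt\s+\dv(q+q')=0,\qquad \dt q+\dv(\Theta-\nb^2\s)=f,\qquad
\Theta\ge\frac{q\otimes q+\nb\s\otimes\nb\s}{\s}.
\end{equation}
Let $\bar\s=\int\s\,dx$, which is independent of $t$. Then
\[
\int_0^T\|\s\|_{L^4}^{\frac43}dt\les\bar\s^{\frac13}\bigg\{\|q\|_{L^\infty_tL^1_x}
+\int_0^T\Big(\bar\s+\|\tr\Theta\|_{L^1}+\|f\|_{L^1}+\|q\|_{L^\infty}\|q'\|_{L^\infty}\Big)dt\bigg\}.
\]
\end{proposition}

\begin{proof}
For each $t$, solve \eqref{MA} with $D=\s/\bar\s$. Subscripts on $\psi$ denote derivatives, $H^{ab}$ are the entries of $H^{-1}$, and repeated indices are summed.

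\smallskip\noindent
$\bullet$ \textbf{Step 1:} The action. Let $\mathcal M(t)=\int q\cdot\nb\psi$, so that $|\mathcal M|\les\|q\|_{L^1}$. For a vector field $X$, set $\|X\|_*^2=\int\s^{-1}HX\cdot X$. By \eqref{MA2}, $\|X\|_*^2\le3\|X\|_{L^\infty}^2$. Since $\nb^2\psi=H-\Id$ and $\int\Delta\s=0$, we obtain from \eqref{cons} that
\begin{align*}
\mathcal M'&=\int(\Theta_{jk}-\dd_{jk}\s)H_{jk}-\int\tr\Theta+\int f\cdot\nb\psi+\int q\cdot\nb\psi_t\\
&\ge\|q\|_*^2+\mathcal Q-\|\tr\Theta\|_{L^1}-C\|f\|_{L^1}+\int q\cdot\nb\psi_t,
\qquad \mathcal Q:=-\int\s H_{jk}\,\dd_{jk}\log\s .
\end{align*}
Differentiating \eqref{MA} in time gives $\dv(\s H^{-1}\nb\psi_t)=-\dv(q+q')$. We multiply by $\psi_t$, integrate, and use the Cauchy-Schwarz inequality to get
\[
\int\s H^{-1}\nb\psi_t\cdot\nb\psi_t\le\|q+q'\|_*^2 .
\]
Consequently $|\int q\cdot\nb\psi_t|\le\|q\|_*\|q+q'\|_*\le\|q\|_*^2+3\|q\|_{L^\infty}\|q'\|_{L^\infty}$, and
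\begin{equation}\label{M1}
\mathcal Q\le\mathcal M'+\|\tr\Theta\|_{L^1}+C\|f\|_{L^1}+3\|q\|_{L^\infty}\|q'\|_{L^\infty}.
\end{equation}

\noindent
$\bullet$ \textbf{Step 2:} Positivity of $\mathcal Q$. Differentiating $\log\det H$ twice, we have
\[
\dd_j\log\s=H^{ab}\psi_{abj},\qquad
\dd_{jk}\log\s=H^{ab}\dd_{ab}H_{jk}-H^{ac}H^{bd}\psi_{abj}\psi_{cdk}.
\]
Since $\dd_a(\s H^{ab})=0$, an integration by parts yields
\[
\mathcal Q=\int\s(\Gamma_1+\Gamma_2),\qquad
\Gamma_1=H^{ab}\psi_{jka}\psi_{jkb},\qquad
\Gamma_2=H_{jk}H^{ac}H^{bd}\psi_{abj}\psi_{cdk}.
\]
At a given point, choose orthonormal coordinates in which $H=\operatorname{diag}(\mu_1,\mu_2,\mu_3)$. Then
\[
\Gamma_1=\sum_{j,k,a}\frac{\psi_{jka}^2}{\mu_a},\qquad
\Gamma_2=\sum_{a,b,j}\frac{\mu_j\psi_{abj}^2}{\mu_a\mu_b},\qquad
\dd_c(H^{\frac12})_{ab}=\frac{\psi_{abc}}{\sqrt{\mu_a}+\sqrt{\mu_b}},
\]
where the last formula follows by differentiating $H^{1/2}H^{1/2}=H$. Therefore
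\begin{equation}\label{M2}
|\dv H^{\frac12}|^2\le3\Gamma_1,\qquad
|H^{\frac12}\nb\log\s|^2=\sum_j\mu_j\Big(\sum_a\frac{\psi_{aaj}}{\mu_a}\Big)^2\le3\Gamma_2 .
\end{equation}

\noindent
$\bullet$ \textbf{Step 3:} Coercivity. Apply Lemma \ref{LEM:Serre} to $B=\s^{5/2}H^{1/2}$, for which $(\det B)^{1/2}=\bar\s^{-1/4}\s^4$. By \eqref{M2} and the Cauchy-Schwarz inequality,
\[
\bar\s^{-\frac16}\bigg(\int\s^4\bigg)^{\frac23}\les\int\s^{\frac52}(\tr H+\Gamma_1+\Gamma_2)^{\frac12}
\le\bigg(\int\s^4\bigg)^{\frac12}\bigg(\int\s\tr H+\mathcal Q\bigg)^{\frac12}.
\]
Moreover, since $|\nb\s|\le\s+|\nb\s|^2/\s$, we have
\[
\int\s\tr H=3\bar\s-\int\nb\s\cdot\nb\psi\les\bar\s+\|\tr\Theta\|_{L^1}.
\]
Hence $\|\s\|_{L^4}^{4/3}\les\bar\s^{1/3}(\mathcal Q+\bar\s+\|\tr\Theta\|_{L^1})$. It remains to insert \eqref{M1} and integrate in time.
\end{proof}

We now apply this to a truncated solution $u=z^L+v$. In the rest of this section and in Section \ref{SEC:energy}, $T$ is a positive integer, and we consider large $N$ such that
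\begin{equation}\label{Hyp}
T+\|v\|_{L^\infty([0,T];H^1)}\le N^\eps .
\end{equation}
We write $X\lea Y$ if $X\le C(\omega,\eps)N^{C_0\eps}Y$ for some absolute constant $C_0$, independent of $\eps$. In particular, $T\lea1$ and $\log N\lea1$.

\begin{corollary}\label{COR:U}
Assume \eqref{Hyp}. Let $R=N^3$ and $U=\PP_{\le R}u$. Then, on $[0,T]$,
\begin{gather}
\|U\|_{L^\infty_tH^1_x}+\|\dt U\|_{L^\infty_tH^{-1}_x}+\|U\|_{L^{8/3}_tL^8_x}\lea1,\label{U1}\\
\|\NN(u)-\NN(U)\|_{L^\infty_tL^1_x}\lea N^{-\frac32}.\label{U2}
\end{gather}
\end{corollary}

\begin{proof}
Write $\NN=\NN(u)$. By \eqref{z} and \eqref{Hyp}, we have $\|u\|_{L^6}+\|\NN\|_{L^{6/5}}+\|U\|_{H^1}\lea1$ and $\|u-U\|_{L^3}\lea R^{-1/2}$. Together with the equation and H\"older's inequality, this gives everything except the $L^{8/3}_tL^8_x$-bound.

We first remove the very high frequencies of the random part. Let
\[
z^\sharp=\sum_{R^7<M\le L}z_M,\qquad w=u-z^\sharp.
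\]
Then $\|w\|_{H^1}\lea1$, $\|z^\sharp\|_{L^\infty}\lea N^{-21}$, $U=\PP_{\le R}w$, and $i\dt w+\Delta w=\NN$. With $p=2\Im(\cj w\nb w)$, a direct computation gives
\begin{align*}
\dt|w|^2+\dv p&=2\Im(\cj w\NN),\\
\dt p+\dv\big(4\Re(\nb\cj w\otimes\nb w)-\nb^2|w|^2\big)&=2\Re(\cj\NN\nb w-\cj w\nb\NN).
\end{align*}
Substituting $w=u-z^\sharp$, the two right-hand sides become, respectively,
\[
f_0:=-2\Im(\cj{z^\sharp}\NN)\qquad\text{and}\qquad
-\tfrac43\nb|u|^6+f_1,\quad f_1:=2\nb\Re(\cj\NN z^\sharp)-4\Re(\cj\NN\nb z^\sharp).
\]

Fix a Schwartz function $G_0\ge0$ on $\R^3$ whose Fourier transform is compactly supported and positive on $\{|\xi|\le2\}$. Let $G$ be the periodization of $G_0(R\,\cdot)$, normalized by $\int G=1$. Set $\bar\s=1+\|w\|^2_{L^\infty_tL^2_x}$ and
\begin{gather*}
\s=\bar\s-\|w(t)\|_{L^2}^2+G*|w|^2,\qquad q=G*p,\qquad q'=-\nb\Delta^{-1}\Big(G*f_0-\int f_0\Big),\\
\Theta=G*\big(4\Re(\nb\cj w\otimes\nb w)+\tfrac43|u|^6\Id\big),\qquad f=G*f_1.
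\end{gather*}
The two equations in \eqref{cons} hold by construction. The inequality holds because, for $\xi\in\R^3$,
\[
(\xi\cdot q)^2+(\xi\cdot\nb\s)^2=4\big|G*(\cj w\,\xi\cdot\nb w)\big|^2\le4\s\,G*|\xi\cdot\nb w|^2 ,
\]
and because the pressure $\frac43|u|^6$ is nonnegative.

We have $\bar\s+\|q\|_{L^1}+\|\tr\Theta\|_{L^1}\lea1$. Since $\|G\|_{L^\infty}\les N^9$, we also have $\|q\|_{L^\infty}\lea N^9$ and $\|q'\|_{L^\infty}\lea N^{-12}$. As for $f$, the first term of $f_1$ contributes $\lea RN^{-21}$ in $L^1$. For the second term, note that $G*(\cj\NN\nb z_M)=G*(\cj{\PP_{>M/8}\NN}\,\nb z_M)$ for $M>R^7$. The operator $\PP_{>M/8}$ annihilates $\NN(\PP_{\le M/128}u)$. Hence, by Sobolev's inequality and \eqref{z},
\[
\|\PP_{>M/8}\NN\|_{L^1}\les\|u\|_{L^5}^4\|\PP_{>M/128}u\|_{L^5}\lea M^{-\frac1{10}}.
\]
Thus $\|f\|_{L^1}\lea1+\sum_MM^{2\al-\frac1{10}}\lea1$.

Proposition \ref{PROP:Mor} now gives $\int_0^T\|\s\|_{L^4}^{4/3}dt\lea1$. Finally, $|G*w|^2\le\s$ by Jensen's inequality, and $\|\PP_{\le R}w\|_{L^8}\les\|G*w\|_{L^8}$ by the choice of $G_0$.
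\end{proof}

\section{Energy estimate for the nonlinear part}\label{SEC:energy}

Our goal in this section is the following a priori bound.

\begin{proposition}\label{PROP:energy}
For almost every $\omega$ and every $v_0\in H^1(\T^3)$, the truncated solutions $u=z^L+v$ satisfy
\[
\sup_L\ \|v\|_{L^\infty([0,T];H^1)}\le C(\omega,v_0)\,T^{\frac1{50}}\qquad\text{for all integers }T\ge1.
\]
\end{proposition}

Throughout, $N$ is large and $\eps$ is so small that each of the finitely many exponents $C_0\eps$ which occur is less than $\eta/20$. We set
\[
T_N=\lfloor N^\eps\rfloor,\qquad \dl=N^{-1+2\eta},\qquad \Lambda\sim N^{\frac13-\eta}\ \text{ dyadic},
\]
and we split the nonlinearity according to the amplitude:
\[
F=F^{\rm lo}+F^{\rm hi},\qquad F^{\rm lo}(\xi)=\gamma(|\xi|/\Lambda)F(\xi),\quad \xi\in\C .
\]
For $\ell^{-1}$ dyadic, we partition $[0,T_N)\times\T^3$ into \emph{$\ell$-cells}, namely products of an interval of length $\ell^2$ and a cube of side $2\pi\ell$.

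\subsection{Finite families of potentials and exceptional sets}
Let $\Psi=(\dd_\xi F^{\rm lo},\dd_{\cj\xi}F^{\rm lo})$, which takes values in $\R\times\C$. Using a smooth dyadic partition of unity in $|\xi|$, write $\Psi=\sum_{1\le\ld\le2\Lambda}\Psi_\ld$. Here $\Psi_\ld$ is supported in $\{|\xi|\le2\ld\}$, it vanishes for $|\xi|\le\ld/2$ if $\ld>1$, and
\[
|\Psi_\ld(\xi)|\le C_1\min(\ld,|\xi|)^4,\qquad \operatorname{Lip}(\Psi_\ld)\les\ld^3 .
\]
For each dyadic $\ld$, fix $\ell_\ld\sim\ld^{-3}N^{-\eta}$ with $\ell_\ld^{-1}$ dyadic.

\begin{definition}
(i) Let $\mathcal V_\ld$ be the set of functions $V_\ld:[0,T_N)\times\T^3\to N^{-1}\Z\times N^{-1}(\Z+i\Z)$ which are constant on $\ell_\ld$-cells, bounded by $C_1\ld^4$, and nonzero on at most $N^{3-3\eta}$ cells. Given $V_\ld\in\mathcal V_\ld$ for each $\ld$, form $\PP_{\le N/32}\sum_\ld V_\ld$ and subtract from its first component the spatial mean of that component. Let $\mathcal W_N$ be the set of the resulting pairs $W=(W_1,W_2)$ which satisfy
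\begin{equation}\label{W1}
\|W\|_{L^\infty_tL^{3/2}_x}\le N^{\frac\eta4}.
\end{equation}
(ii) Let $\mathcal X_N$ be the set of all unions $\Xi$ of at most $N^{3-\eta}$ of the $N^{-1}$-cells.
\end{definition}

These families are deterministic. The number of cells and the number of possible values are $N^{O(1)}$, so that
\begin{equation}\label{entropy}
\log\#(\mathcal W_N\times\mathcal X_N)\les N^{3-\eta}\log N .
\end{equation}
Each $W\in\mathcal W_N$ has frequencies $|k|\le N/16$, and $W_1$ is real with mean zero. Interpolating \eqref{W1} with $\|W\|_{L^\infty}\les\Lambda^4$, we also have
\begin{equation}\label{W2}
\|W\|_{L^\infty_tL^2_x}^2+\|W\|_{L^\infty_tL^3_x}\les\Lambda^2N^{\eta}\les N^{\frac23}.
\end{equation}

In the next two lemmas, we assume \eqref{Hyp}, $U$ is as in Corollary \ref{COR:U}, and $N$ is sufficiently large depending on $\omega$.

\begin{lemma}\label{LEM:W}
There exists $W\in\mathcal W_N$ such that
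\[
\big\|\Psi(U)-(m(U),0)-W\big\|_{L^\infty([0,T];L^2)}\lea N^{-\eta}.
\]
\end{lemma}

\begin{proof}
On an $\ell_\ld$-cell $[t_0,t_0+\ell_\ld^2)\times Q$ with $t_0<T$, let $U^\ld$ be the average of $U(t_0)$ over $Q$. By \eqref{U1} and interpolation between $H^1$ and $H^{-1}$, we have $\|U(t)-U(t_0)\|_{L^2}\lea|t-t_0|^{1/2}$. The inequalities of Poincar\'e and Jensen then give
\[
\|U-U^\ld\|_{L^\infty_tL^2_x}\lea\ell_\ld,\qquad\|U^\ld\|_{L^\infty_tL^6_x}\lea1 .
\]
For $t<T$, let $V_\ld$ be obtained from $\Psi_\ld(U^\ld)$ by rounding each real coordinate toward zero to a multiple of $N^{-1}$. Set $V_\ld=0$ for $t\ge T$. By Chebyshev's inequality (or trivially if $\ld=1$), the number of cells on which $V_\ld\ne0$ is
\[
\lea\ell_\ld^{-5}\ld^{-6}\sim\ld^9N^{5\eta}\les N^{3-4\eta}.
\]
Thus $V_\ld\in\mathcal V_\ld$. Since $\|V_\ld\|_{L^{3/2}}\les\|U^\ld\|_{L^6}^4\lea1$, the associated pair $W$ satisfies \eqref{W1}. Furthermore,
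\[
\Big\|\Psi(U)-\PP_{\le N/32}\sum_\ld V_\ld\Big\|_{L^2}
\les\frac{\|\nb\Psi(U)\|_{L^2}}N+\sum_\ld\|\Psi_\ld(U)-V_\ld\|_{L^2}
\lea\frac{\Lambda^3}N+\sum_\ld\Big(\ld^3\ell_\ld+\frac1N\Big)\lea N^{-\eta}.
\]
Finally, the first component of $\Psi(U)$ equals $3|U|^4$ where $|U|\le\Lambda$. Its mean therefore differs from $m(U)$ by $O(\int_{|U|>\Lambda}|U|^4)\lea\Lambda^{-2}$. This accounts for the subtraction of the mean.
\end{proof}

\begin{lemma}\label{LEM:Xi}
There exists $\Xi\in\mathcal X_N$ such that
\[
\|\ind_{\Xi^c}F^{\rm hi}(U)\|_{L^1([0,T]\times\T^3)}\lea N^{-1-3\eta}.
\]
\end{lemma}

\begin{proof}
Fix a dyadic $M_1\sim N^{5/4}$. Set $U_N=\PP_{\le N}U$, set $U_M=\PP_MU$ for $N<M\le M_1$, and let
\[
\ld_M=\tfrac12\Lambda(M/N)^{\frac23},\qquad N\le M\le M_1 .
\]
Let $\Xi_M$ be the collection of $N^{-1}$-cells in $[0,T)\times\T^3$ on which $\sup|U_M|>\ld_M$, and let $\Xi$ be the union of all the cells in all the $\Xi_M$.

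\smallskip\noindent
$\bullet$ \textbf{Step 1:} The number of cells. Let $n_M(t)$ be the number of grid cubes $Q$ of side $2\pi/N$ such that $\sup_Q|U_M(t)|\ge\ld_M/2$. Since $U_M$ has frequencies $O(M)$, the Sobolev embedding on cubes of side $2\pi/M$ and Bernstein's inequality give
\[
n_M(t)\les M^3\ld_M^{-r}\|U_M(t)\|_{L^r}^r,\qquad r>3 .
\]
By \eqref{U1}, $\|\dt U_M\|_{L^\infty}\lea M^{5/2}$. Note also that $\ld_MM^{-5/2}\le N^{-2}$. Hence, if $I\times Q\in\Xi_M$, then $Q$ is counted in $n_M(t)$ for all $t$ in a subinterval of $I$ of length $\gtrapprox\ld_MM^{-5/2}$. It follows that
\[
\#\Xi_M\lea M^{\frac{11}2}\ld_M^{-r-1}\int_0^T\|U_M\|_{L^r}^rdt .
\]
For $M=N$, we take $r=\frac{20}3$ and use $\|h\|_{L^{20/3}}^{20/3}\le\|h\|_{L^8}^{8/3}\|h\|_{L^6}^4$. By \eqref{U1},
\[
\#\Xi_N\lea N^{\frac{11}2}\Lambda^{-\frac{23}3}\sim N^{\frac{53}{18}+\frac{23}3\eta}\le N^{3-2\eta}.
\]
For $M>N$, we take $r=4$ and use $\|h\|_{L^4}^4\le\|h\|_{L^8}^{8/3}\|h\|_{L^2}^{4/3}$ with $\|U_M\|_{L^2}\lea M^{-1}$. This gives
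\[
\#\Xi_M\lea M^{\frac{25}6}\ld_M^{-5}\sim M^{\frac56}N^{\frac53+5\eta}\les N^{\frac{65}{24}+5\eta}\le N^{3-2\eta}.
\]
Summing in $M$, we see that $\Xi\in\mathcal X_N$.

\smallskip\noindent
$\bullet$ \textbf{Step 2:} The estimate outside $\Xi$. On $\Xi^c$ we have $|U_N|\le\Lambda/2$, while $F^{\rm hi}(U)=0$ unless $|U|\ge\Lambda$. Hence $|F^{\rm hi}(U)|\les|U-U_N|^5$ on $\Xi^c$. For $N<M\le M_1$,
\[
\|\ind_{\Xi^c}U_M\|_{L^5_{t,x}}^5\le\ld_M^3\|U_M\|_{L^2_{t,x}}^2\lea\Lambda^3N^{-2}\sim N^{-1-3\eta}.
\]
For the remaining part, H\"older's and Sobolev's inequalities with \eqref{U1} yield
\[
\|\PP_{>M_1}U\|_{L^5_{t,x}}^5\les\int_0^T\|U\|_{L^8}^{\frac83}\|\PP_{>M_1}U\|_{L^{7/2}}^{\frac73}dt\lea M_1^{-\frac56}\sim N^{-\frac{25}{24}}.
\]
Since $\frac1{24}>3\eta$, the lemma follows.
\end{proof}

\subsection{Construction of test functions}\label{SUB:test}
This subsection does not involve the solution, and the implicit constants are deterministic. Partition $[0,T_N)$ into the intervals $J_l=[l\dl,(l+1)\dl)\cap[0,T_N)$. Given $W\in\mathcal W_N$ and $f\in\mathcal H_N$, set
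\begin{equation}\label{zeta}
\zeta=S(t)f,\qquad
\zeta_1(t)=-i\int_{l\dl}^tS(t-t')\big(W_1\zeta-W_2\cj\zeta\big)(t')\,dt'\quad\text{for }t\in J_l .
\end{equation}
Both functions have frequencies $|n|\le2N$.

\begin{definition}
For $(W,\Xi)\in\mathcal W_N\times\mathcal X_N$, let $\mathcal G(W,\Xi)$ be the set of $f\in\mathcal H_N$ such that
\begin{gather}
\|\zeta\|_{L^\infty([0,T_N)\times\T^3)}\le N^\eps,\qquad
\|\zeta_1\|_{L^\infty([0,T_N)\times\T^3)}\le N^{-\frac14},\label{G1}\\
\|\nb\zeta\|_{L^\infty(\Xi)}\le N^{-1},\label{G2}\\
\sum_l\bigg\|\int_{J_l}S(-t)\big(W_1\zeta-W_2\cj\zeta\big)dt\bigg\|_{L^2}\le N^{-\frac\eta2}.\label{G3}
\end{gather}
\end{definition}

The function $\dd_j\phi_N^\omega$ typically does not belong to these sets. The point is that it lies close to every one of them.

\begin{proposition}\label{PROP:test}
Almost surely, for all sufficiently large $N$, all $j=1,2,3$, and all $(W,\Xi)\in\mathcal W_N\times\mathcal X_N$, we have
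\[
\dist_{L^2}\big(\dd_j\phi_N^\omega,\ \mathcal G(W,\Xi)\big)\les N^{\al-\frac\eta4}.
\]
\end{proposition}

\begin{proof}
Fix $N$, $j$, and $(W,\Xi)$. Write $\dd_j\phi^\omega_N=\mathcal Dg$, where $g$ is a standard Gaussian vector in $\mathcal H_N$ and $\mathcal D$ is diagonal. By \eqref{rand},
\[
\|\mathcal D\|\les N^{-\frac32+\al}.
\]
Let $k_0=\lceil\log N\rceil$. Consider the subspace of those $f\in\mathcal H_N$ for which all space-time derivatives of $S(t)f$ of order at most $k_0$ vanish at the center of every cell of $\Xi$. Its codimension is
\[
d_0\les N^{3-\eta}(\log N)^4.
\]
Let $\Pi$ be the orthogonal projection onto this subspace, and take $f=\Pi\mathcal Dg$. In Steps 1--3, we show that $f\in\mathcal G(W,\Xi)$ with probability $1-o(1)$ as $N\to\infty$, uniformly in $(W,\Xi)$.

\smallskip\noindent
$\bullet$ \textbf{Step 1:} Proof of \eqref{G1}. Let $\mathcal K(\tau,x)=\sum_{n\in[-2N,2N]^3}e^{i(n\cdot x-\tau|n|^2)}$. This is a product of three one-dimensional sums. By van der Corput's second derivative test, each of them is $O(|\tau|^{-1/2}+N|\tau|^{1/2})$. Interpolating with $\|\mathcal K(\tau)\|_{L^2}\sim N^{3/2}$, we find
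\[
\|\mathcal K(\tau)\|_{L^6}\les N^{\frac12}\min\big(N^2,N^{4\eta}|\tau|^{-1}\big),\qquad|\tau|\le\dl .
\]
In the formula for $\zeta_1$, the operator $S(t-t')$ acts as convolution with $\mathcal K(t-t')$. Hence, by \eqref{W2}, for any element $f$ of $\mathcal H_N$,
\[
|\zeta_1(t,x)|\les\int_0^\dl\|\mathcal K(\tau)\|_{L^6}d\tau\,\|W\|_{L^\infty_tL^3_x}\|f\|_{L^2}\les N^{\frac76+5\eta}\|f\|_{L^2},
\qquad|\zeta(t,x)|\les N^{\frac32}\|f\|_{L^2}.
\]
For $f=\Pi\mathcal Dg$, the values $\zeta_1(t,x)$ and $\zeta(t,x)$ are therefore real-linear functionals of $g$, of norm $O(N^{-3/10})$ and $O(N^\al)$ respectively. With probability $1-o(1)$ we have $\|f\|_{L^2}\le N$, and then both functions are Lipschitz on each $J_l\times\T^3$ with constant $N^{O(1)}$. Applying Lemma \ref{LEM:G}\,(i) on a grid of $N^{O(1)}$ points gives \eqref{G1}.

\smallskip\noindent
$\bullet$ \textbf{Step 2:} Proof of \eqref{G2}. When $\|f\|_{L^2}\le N$, we have $|\dt^a\dd_x^\beta\nb\zeta|\les N^{2a+|\beta|+7/2}$, uniformly in $a$ and $\beta$. By the definition of $\Pi$ and Taylor's formula, on each cell of $\Xi$ we obtain $|\nb\zeta|\les N^{7/2}C^{k_0}/k_0!$. This is smaller than any fixed power of $N$ when $N$ is large.

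\smallskip\noindent
$\bullet$ \textbf{Step 3:} Proof of \eqref{G3}. We use the following sampling inequality. If $|J|\le\dl$ and every interval of length $\dl^{-1}$ contains $\Omega_n$ for at most $\mathfrak m$ indices $n$, then
\begin{equation}\label{sieve}
\sum_n\bigg|\int_Jb(t)e^{it\Omega_n}dt\bigg|^2\les\mathfrak m\,\dl\,\|b\|_{L^2(J)}^2 .
\end{equation}
Indeed, translate $J$ into $[0,\dl]$ and let $\widehat b$ be the Fourier transform of $\ind_Jb$. On each interval $J'$ of length $\dl^{-1}$ we have $\sup_{J'}|\widehat b|^2\les\int_{J'}(\dl|\widehat b|^2+\dl^{-1}|\widehat b\,'|^2)$, and \eqref{sieve} follows from Plancherel's theorem.

Let $B_1f=\int_{J_l}S(-t)(W_1S(t)f)dt$ and $B_2f=\int_{J_l}S(-t)(W_2\cj{S(t)f})dt$ for $f\in\mathcal H_N$. Then
\[
\|B_i\|_{\rm HS}^2=\sum_{|k|\le N/16}\ \sum_{N/2<|n|\le N}\bigg|\int_{J_l}\widehat W_i(t,k)e^{it\Omega^{(i)}_{n,k}}dt\bigg|^2,
\]
where $\Omega^{(1)}_{n,k}=2n\cdot k+|k|^2$ and $\Omega^{(2)}_{n,k}=|k-n|^2+|n|^2$. For $i=1$, only $k\ne0$ contributes. Counting along a coordinate with $|k_\nu|\sim|k|$, we may take $\mathfrak m\les N^2(1+\dl^{-1}|k|^{-1})$. For $i=2$, each $n$ has a coordinate with $|n_\nu|\ge N/4$, and there $|\dd_{n_\nu}\Omega^{(2)}_{n,k}|\ge N/2\ge\dl^{-1}$. We may thus take $\mathfrak m\les N^2$. By \eqref{sieve}, \eqref{W1}, \eqref{W2}, and the embedding $L^{3/2}\subset H^{-1/2}$,
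\[
\|B_1\|_{\rm HS}^2+\|B_2\|_{\rm HS}^2\les N^2\int_{J_l}\big(\dl\|W\|_{L^2}^2+\|W_1\|_{H^{-1/2}}^2\big)dt\les\dl N^{2+\frac\eta2}.
\]
By Lemma \ref{LEM:G}\,(ii), the expectation of the left-hand side of \eqref{G3} is at most
\[
C\,\frac{T_N}\dl\cdot N^{-\frac32+\al}\cdot\dl^{\frac12}N^{1+\frac\eta4}\les N^{\eps+\al-\frac34\eta}.
\]
Markov's inequality now gives \eqref{G3}.

\smallskip\noindent
$\bullet$ \textbf{Step 4:} Concentration. We have $\mathbb E\|(\Id-\Pi)\mathcal Dg\|_{L^2}^2\le d_0\|\mathcal D\|^2$. Together with Steps 1--3, this shows that the function
\[
\Phi(g)=\dist_{L^2}\big(\mathcal Dg,\mathcal G(W,\Xi)\big)
\]
is at most $10\,d_0^{1/2}\|\mathcal D\|$ with probability at least $\frac12$. It is $\|\mathcal D\|$-Lipschitz. By Lemma \ref{LEM:G}\,(iii) with $r^2=N^{3-\eta/2}\ge d_0$,
\[
P\big(\Phi(g)>CN^{\al-\frac\eta4}\big)\le\exp\big(-cN^{3-\frac\eta2}\big).
\]
In view of \eqref{entropy}, these probabilities are summable over $(W,\Xi)$, $j$, and $N$. The Borel-Cantelli lemma completes the proof.
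\end{proof}

\subsection{Proof of Proposition \ref{PROP:energy}}
Fix $\omega$ such that \eqref{z} and the conclusion of Proposition \ref{PROP:test} hold. Neither condition involves $v_0$. We first estimate a single term of \eqref{ME2}.

\begin{lemma}\label{LEM:corr}
There exists $N_\omega$ with the following property. If a truncated solution satisfies \eqref{Hyp} for some $N_\omega\le N\le L$, then
\[
\sup_{0\le t\le T}\bigg|\Big[\Re\jb{\nb v,\nb z_N}\Big]_0^t\bigg|\les_\omega N^{-\frac\eta5}.
\]
\end{lemma}

\begin{proof}
Let $U$, $W$, and $\Xi$ be given by Corollary \ref{COR:U} and Lemmas \ref{LEM:W} and \ref{LEM:Xi}. Since $\jb{\nb z^L,\nb z_N}$ is constant in time, we may replace $v$ by $u$, and then by $U$. Fix $j$ and set $y=\dd_jU$, so that $\|y\|_{L^2}\lea1$. By Proposition \ref{PROP:test}, there exists $f\in\mathcal G(W,\Xi)$ with $\|f-\dd_j\phi_N^\omega\|_{L^2}\lea N^{-\eta/4}$. Let $\zeta$ and $\zeta_1$ be as in \eqref{zeta}. As $S(t)$ is unitary, $|\jb{y,\dd_jz_N-\zeta}|\lea N^{-\eta/4}$ at all times. It therefore suffices to prove
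\begin{equation}\label{C1}
\bigg|\Big[\Re\jb{y,\zeta}\Big]_0^t\bigg|\lea N^{-\frac\eta2},\qquad 0\le t<T.
\end{equation}

We have $i\dt y+\Delta y=\PP_{\le R}\dd_j\NN(u)$, and $\PP_{\le R}$ acts as the identity on $\zeta$ and $\zeta_1$. Since $W_1$ is real,
\[
\Re\big\langle y,-i(W_1\zeta-W_2\cj\zeta)\big\rangle=-\Im\jb{W_1y+W_2\cj y,\zeta}.
\]
Hence, almost everywhere on each $J_l$,
\[
\frac d{dt}\Re\jb{y,\zeta+\zeta_1}=\Im\big\langle\dd_j\NN(u)-W_1y-W_2\cj y,\zeta\big\rangle+\Im\jb{\dd_j\NN(u),\zeta_1}
=\Im(\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}),
\]
where
\begin{align*}
\mathrm I&=\big\langle\dd_jF^{\rm lo}(U)-m(U)y-W_1y-W_2\cj y,\zeta\big\rangle,&
\mathrm{II}&=-\jb{F^{\rm hi}(U),\dd_j\zeta},\\
\mathrm{III}&=\jb{\dd_j\NN(U),\zeta_1},&
\mathrm{IV}&=-\jb{\NN(u)-\NN(U),\dd_j(\zeta+\zeta_1)}.
\end{align*}
We integrate this identity over $J_l\cap[0,t]$ and sum in $l$.

The function $\zeta_1$ vanishes at the left endpoint of each $J_l$. We bound its limits at the right endpoints by \eqref{G3}, and its value at the final time $t$ by \eqref{G1}. The boundary terms containing $\zeta_1$ are thus $\lea N^{-\eta/2}$ in total.

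By the chain rule, Lemma \ref{LEM:W}, and \eqref{G1},
\[
|\mathrm I|\les\big\|\Psi(U)-(m(U),0)-W\big\|_{L^2}\|y\|_{L^2}\|\zeta\|_{L^\infty}\lea N^{-\eta}.
\]
For $\mathrm{II}$, we use \eqref{G2} on $\Xi$. On $\Xi^c$, we use Lemma \ref{LEM:Xi} and the bound $\|\nb\zeta\|_{L^\infty}\lea N$, which follows from Bernstein's inequality. This gives
\[
\int_0^T|\mathrm{II}|\,dt\lea N^{-1}+N^{-3\eta}.
\]
For $\mathrm{III}$, we split $F(U)$ by the cutoff $\gamma(|U|/N^{1/2})$ and integrate by parts in the piece of large amplitude. By H\"older's inequality,
\begin{align*}
|\jb{\dd_jF(U),\zeta_1}|
&\les\|\zeta_1\|_{L^\infty}\bigg\{\|\nb U\|_{L^2}\bigg(\int_{|U|\le2N^{1/2}}|U|^8\bigg)^{\frac12}+N\int_{|U|\ge N^{1/2}}|U|^5\bigg\}\\
&\les\|\zeta_1\|_{L^\infty}N^{\frac16}\|U\|_{L^8}^{\frac83}\big(\|\nb U\|_{L^2}\|U\|_{L^6}+\|U\|_{L^6}^4\big).
\end{align*}
Also, $|m(U)\jb{y,\zeta_1}|\lea\|\zeta_1\|_{L^\infty}$. Hence \eqref{U1} and \eqref{G1} yield
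\[
\int_0^T|\mathrm{III}|\,dt\lea N^{\frac16-\frac14}=N^{-\frac1{12}}.
\]
Finally, $|\mathrm{IV}|\lea N^{-1/2}$ by \eqref{U2}, \eqref{G1}, and Bernstein's inequality. This proves \eqref{C1}.
\end{proof}

We can now prove Proposition \ref{PROP:energy}. Fix $L$ and $T$, and let
\[
A=1+\|v\|_{L^\infty([0,T];H^1)},
\]
which is finite since the truncated solution is smooth. From now on, constants may depend on $\omega$ and $\|v_0\|_{H^1}$. Define $\E(v)$ by \eqref{ME} with $z=z^L$. Then
\[
E(u)=\E(v)+\sum_{N\le L}\Re\jb{\nb v,\nb z_N}+\tfrac12\|\nb z^L\|_{L^2}^2 .
\]
The left-hand side and the last term are conserved, so \eqref{ME2} holds with the sum restricted to $N\le L$. By \eqref{z}, we have $\E(v)(0)\les1$, and conservation of mass gives $\|v(t)\|_{L^2}\les1$.

Let $N_0$ be the smallest dyadic number exceeding $N_\omega+(A+T)^{1/\eps}$. Then \eqref{Hyp} holds for every $N\ge N_0$. We apply Lemma \ref{LEM:corr} to these frequencies, and the Cauchy-Schwarz inequality with \eqref{z} to the others. Since $2\al/\eps=\frac1{50}$, we obtain
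\[
A^2\les1+AN_0^{2\al}+\sum_{N\ge N_0}N^{-\frac\eta5}\les A(A+T)^{\frac1{50}}.
\]
Therefore $A\les T^{1/50}$, uniformly in $L$. \qed

\section{Proof of Theorem \ref{THM:1}}\label{SEC:proof}

Fix $\omega$ as in Proposition \ref{PROP:energy}, $v_0\in H^1(\T^3)$, and an integer $T\ge1$. We first convert the energy bound into a space-time bound. This is done by comparison with exact solutions, following the probabilistic perturbation argument of \cite{BOP,OOP}.

\begin{lemma}\label{LEM:Y}
There exist $\tau\in(0,1]$ and $K<\infty$, independent of $L$, such that every truncated solution satisfies $\|v\|_{Y^1(I)}\le K+1$ on each interval $I\subset[0,T]$ with $|I|\le\tau$.
\end{lemma}

\begin{proof}
By Proposition \ref{PROP:energy}, $\|v(t)\|_{H^1}\le A$ on $[0,T]$, with $A$ independent of $L$. Let $t_0=\min I$ and let $w$ solve \eqref{NLS} with $w(t_0)=v(t_0)$. By Lemma \ref{LEM:IP}, $\|w\|_{Y^1(I)}\le K=K(A)$. The difference $h=v-w$ satisfies $h(t_0)=0$ and $i\dt h+\Delta h=\NN(u)-F(w)$. Moreover,
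\[
\nb\big(\NN(u)-F(w)\big)=F'(u)\nb h+\big(F'(u)-F'(w)\big)\nb w+\LL_u\nb z^L-m(u)\nb v ,
\]
and $u-w=h+z^L$.

Let $J=[t_1,t_2]\subset I$ and suppose that $\|w\|_{Z(J)}$, $\|h\|_{Z(J)}$, and $\|z^L\|_{Z(J)}$ are at most $c\le1$. We estimate the first two terms above by Lemma \ref{LEM:pot}, the third by Lemma \ref{LEM:rnd}, and the last in $L^1_tL^2_x$. The undifferentiated source is $O_{A,\omega}(\tau^{1/2})$ in $L^1_tL^2_x$, since the $Z$-norm controls the $L^{10}_{t,x}$-norm. By Lemma \ref{LEM:lin}\,(i) and \eqref{Z}, we get
\[
\|h\|_{Y^1(J)}\les\|h(t_1)\|_{H^1}+c^3(1+K)\|h\|_{Y^1(J)}+C(A,\omega)\tau^{\frac1{11}}.
\]
Choosing $c=c(K)$ small, we conclude that
\begin{equation}\label{P1}
\|h\|_{Y^1(J)}\les\|h(t_1)\|_{H^1}+C(A,\omega)\tau^{\frac1{11}}.
\end{equation}

Now divide $I$ into $O_K(1)$ intervals on which $\|w\|_Z\le c$. If $\tau=\tau(A,\omega)$ is small, then $\|z^L\|_{Z(I)}\le c$ by \eqref{Z}. On the first interval, \eqref{P1} improves the assumption $\|h\|_{Z(J)}\le c$ to $\|h\|_{Z(J)}\le c/2$. By continuity in $t_2$, \eqref{P1} holds on the whole of this interval. Repeating the argument $O_K(1)$ times, we find $\|h\|_{Y^1(I)}\le C'(A,\omega)\tau^{1/11}\le1$ for small $\tau$.
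\end{proof}

We now return to the original equation. Let $u^L$ be the smooth solution to \eqref{NLS} from Theorem \ref{THM:1}\,(iii). Then
\[
u^L=e^{-i\theta^L}(z^L+v^L),\qquad\theta^L(t)=\int_0^tm(u^L)\,dt',
\]
where $z^L+v^L$ is the truncated solution. Multiplication by $e^{-i\theta^L(t)}$ preserves the $Z$-norm. Hence Lemma \ref{LEM:Y} and \eqref{Z} give
\begin{equation}\label{P2}
\sup_L\Big(\|u^L\|_{Z([0,T])}+\|v^L\|_{Y^1([0,T])}\Big)<\infty .
\end{equation}

Suppose that $u$ and $u'$ are two solutions to \eqref{NLS} in $C_tL^2_x\cap Y^0\cap Z$ on $[0,T]$. By Lemmas \ref{LEM:lin} and \ref{LEM:pot}, on any subinterval $J=[t_1,t_2]$ of length at most $1$,
\[
\|u-u'\|_{Y^0(J)}\les\|u(t_1)-u'(t_1)\|_{L^2}+\big(\|u\|_{Z(J)}+\|u'\|_{Z(J)}\big)^4\|u-u'\|_{Y^0(J)}.
\]
Dividing $[0,T]$ into intervals on which both $Z$-norms are small, we obtain
\begin{equation}\label{P3}
\|u-u'\|_{Y^0([0,T])}\le C\big(T,\|u\|_{Z([0,T])},\|u'\|_{Z([0,T])}\big)\,\|u(0)-u'(0)\|_{L^2}.
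\end{equation}
The same argument applies on any compact interval containing $0$, which proves the uniqueness in (ii).

By \eqref{P2} and \eqref{P3}, the sequence $\{u^L\}$ is Cauchy in $Y^0([0,T])$. Its limit $u$ belongs to $C([0,T];L^2)$ and, by Fatou's lemma, to $Z([0,T])$. Interpolating with the uniform $L^{10}_{t,x}$-bound, we see that $u^L\to u$ in $L^5_{t,x}$. Hence $u$ solves \eqref{NLS} with $u(0)=v_0+\phi^\omega$, and $\theta^L\to\theta$ uniformly. It follows that
\[
v^L\longrightarrow v:=e^{i\theta}u-S(t)\phi^\omega\qquad\text{in }C([0,T];L^2).
\]
By \eqref{P2} and lower semicontinuity, $v\in Y^1([0,T])$, and therefore $v\in C([0,T];H^1)$. The bound in Proposition \ref{PROP:energy} passes to the limit, which gives (i).

Finally, $v^L\to v$ in $C([0,T];H^s)$ for every $s<1$ by interpolation, and $z^L\to S(t)\phi^\omega$ in $C(\R;H^s)$ whenever $\phi^\omega\in H^s$. This gives (iii) and the stated regularity of $u$. Since $T$ was arbitrary, the proof of Theorem \ref{THM:1} is complete. \qed

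\end{document}
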